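# Homological mirror symmetry for K3 surfaces with irrational Kähler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hacking and Keating proved homological mirror symmetry for K3 surfaces with integral Kähler class. Their mirrors have Picard rank 19 and are specified up to a change of Novikov parameter. We extend their theorem to real ample classes. The mirrors are explicit K3 surfaces of every Picard rank from 1 to 19, possibly twisted by a Brauer class, and no undetermined change of parameter remains. We give a necessary and sufficient lattice condition for such a mirror to exist.

## 1. Introduction

Let $\omega$ be a Kähler form on a K3 surface $X$. Let $\Lambda$ be the Novikov field of series $\sum c_iT^{t_i}$ with $c_i\in\mathbb C$ and real $t_i\to\infty$. Let $\mathcal F(X,\omega)$ be the split-closed derived Fukaya category over $\Lambda$. Identify $H=H^2(X,\mathbb Z)$ with $H_2(X,\mathbb Z)$, and put
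$$N=H\cap[\omega]^\perp .$$
Call $\omega$ of **projective type** if $N_{\mathbb R}$ contains a positive definite plane. Equivalently, $N$ has signature $(2,\rho)$ with $0\le\rho\le19$. This holds whenever $X$ is projective and $[\omega]$ is a real ample class. We have $\rho=19$ exactly when $[\omega]$ is proportional to an integral class.

### Previous results

- Seidel [Se] proved homological mirror symmetry for the quartic surface.
- Sheridan and Smith [SS1] proved it for the finitely many Greene–Plesser families of K3 surfaces. Their Kähler forms are ambient and may be irrational.
- Hacking and Keating [HK] proved it for all integral classes. Their equivalence is $\mathcal F(X,\omega)\simeq\psi^*D^b(\mathcal Y_\eta)$, where $\mathcal Y_\eta$ has Picard rank 19 and $\psi$ is an undetermined automorphism of $\mathbb C[[q]]$. They leave more general Kähler classes to future work.

The theorem for Batyrev mirror pairs in [G+] assumes dimension at least 3. I know of no previous general theorem for $\rho\le18$.

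### The mirror

Let $f\in N$ be primitive and isotropic, and define $m>0$ by $f\cdot N=m\mathbb Z$. The lattice $\Gamma=(H\cap f^\perp)/\mathbb Zf$ is even and unimodular of signature $(2,18)$. Write $\bar\omega\in\Gamma_{\mathbb R}$ for the image of $[\omega]$. Its orthogonal complement $\bar\omega^\perp$ in $\Gamma$ has signature $(1,\rho-1)$.

Let $M\subset\Gamma$ be primitive of signature $(1,*)$, and put $P=M^\perp$. Let $w\in P_{\mathbb R}$ have $w^2>0$, and let $P^+$ be the component of the positive cone containing $w$. Write $U=\langle e,e'\rangle$ for the hyperbolic plane. The moduli space $\mathcal M_M$ of $M$-polarised K3 surfaces [Do] is a quotient of the tube domain $P_{\mathbb R}+iP^+$. The point $z$ has period $e'+z-\frac{z^2}{2}e$ in $(U\oplus\Gamma)_{\mathbb C}$.

Embed the Baily–Borel compactification by modular forms $\varphi_0,\dots,\varphi_k$. Substitute into their Fourier expansions:
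$$\varphi(z)=\sum_{\beta\in P^\vee\cap\overline{P^+}}c_\beta e^{2\pi i\,\beta\cdot z}\qquad\longmapsto\qquad \varphi(T^w)=\sum_\beta c_\beta T^{\beta\cdot w}\in\Lambda .$$
This defines a point
$$p_M(w)=[\varphi_0(T^w):\dots:\varphi_k(T^w)]\in\mathcal M_M(\Lambda).$$
It avoids the boundary, because for real $0<T<1$ the series converge to the coordinates of an interior point. If $w^\perp=M$, the substitution is injective, so $p_M(w)$ is a geometric generic point.

Define $Y_{\omega,f}$ to be the K3 surface over $\Lambda$ at the point $p_{\bar\omega^\perp}(\bar\omega)$. Its Picard lattice is $\bar\omega^\perp$, of rank $\rho$.

### New results

**Theorem A.** *Let $\omega$ be of projective type and let $f\in N$ be primitive and isotropic. If $\rho=19$, choose $f$ with $m=1$, as is always possible. Then there are a class $\alpha\in\operatorname{Br}(Y_{\omega,f})$ of order $m$ and a $\Lambda$-linear $A_\infty$ quasi-equivalence*
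$$\mathcal F(X,\omega)\simeq D^b(Y_{\omega,f},\alpha).$$

**Theorem B.** *Let $\omega$ be of projective type. The numerical Grothendieck group of $\mathcal F(X,\omega)$, with the form $-\chi$, is isometric to $N$. Moreover:*

1. *$\mathcal F(X,\omega)$ is the derived category of a twisted projective K3 surface if and only if $N$ contains a nonzero isotropic vector.*
2. *It is the derived category of an untwisted projective K3 surface if and only if $N$ contains $U$.*

By Meyer's theorem, the condition in (1) always holds for $\rho\ge3$.

For any $M$ as above, take $[\omega]$ very general in $M^\perp\otimes\mathbb R\subset(U\oplus\Gamma)_{\mathbb R}\cong H_{\mathbb R}$. Theorem A then realises a geometric generic $M$-polarised K3 surface as a mirror. This includes the generic polarised K3 surface of every degree.

For $\rho=19$, the new content of Theorem A is the determination of the mirror map. That conclusion is expected from the Hodge-theoretic methods of [GPS, GS]; our proof is different.

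I do not identify $\alpha$ beyond its order and twisted Mukai lattice. I construct no mirror when $N$ is anisotropic or $\omega$ is not of projective type.

**Method.** We approximate $\omega$ by rational forms sharing a Lagrangian fibration, and apply [HK] to each. The Lagrangian translations of [HK] show that the resulting mirrors form a bounded family. Fukaya's trick [Fu] then expresses $\mathcal F(X,\omega)$ as a limit of their derived categories. We take the limit using an ultraproduct, a device applied to categories in [BSS].

## 2. Preliminaries

### Fukaya categories

We use the construction of [Se, §8], as do [SS2] and [HK], allowing tame almost complex structures. A *brane* $\mathbf L$ is a closed connected graded spin Lagrangian $L$, together with a tame $J_L$ that has no nonconstant holomorphic spheres and no nonconstant discs on $L$. A generic compatible $J_L$ has this property [Se, Lemma 8.4].

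We use the following standard facts.

- **(F1)** The ends of a smooth path of branes $(L_t,J_t)$ are isomorphic if $L_t$ is a Hamiltonian isotopy. This is the usual continuation argument, since no disc can bubble along the path.
- **(F2)** Isotopic graded Lagrangian spheres are isomorphic, for any choices of $J_L$ [Se, Lemma 8.14].
- **(F3)** We have $\chi(\mathbf L,\mathbf L')=-[L]\cdot[L']$ and $HF^0(\mathbf L,\mathbf L)=\Lambda$, and Floer-theoretic Poincaré duality holds.

Rescaling $\omega$ by $t>0$ amounts to substituting $T^t$ for $T$.

### Moduli spaces

For K3 surfaces we use [Do, H2] and the Lefschetz principle. A K3 surface $Y$ with a primitive embedding $M\to\operatorname{Pic}Y$ gives a point of $\mathcal M_M$, and this point determines $Y$. For $M'\subset M$, the morphism $\mathcal M_M\to\mathcal M_{M'}$ is finite. It sends $p_M(w)$ to $p_{M'}(w)$, by restriction of modular forms.

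For $A\in\Gamma$ with $A^2>0$, we write $\mathcal M_A$ and $p_A$ when $M=\Gamma\cap\mathbb QA$. This is the coarse moduli space of K3 surfaces with ADE singularities and an ample class with the square and divisibility of $A$.

For primitive $h\in\Gamma$ with $h^2>0$, the space $\mathcal M_{h^\perp}$ is a modular curve. Each splitting $U\oplus\mathbb Zh=U'\oplus\mathbb Zh'$ with $U'\cong U$ defines a *standard cusp*. Its local parameter is $e^{2\pi i\tau}$, where $z=\tau h'$ is the tube coordinate for $U'$. Changes of marking permute the standard cusps.

### Three elementary lemmas

Let $V$ be a finite-dimensional $\mathbb Q$-vector space, and let $\lambda_0:V\to\mathbb R$ be linear and injective. Let $\mathbb K(\lambda_0)$ be the ring of sums $g=\sum c_vx^v$, supported in a finitely generated subgroup of $V$, such that
$$g(\lambda)=\sum c_vT^{\lambda(v)}$$
converges in $\Lambda$ for all $\lambda$ in some neighbourhood of $\lambda_0$. Convergence means that only finitely many terms lie below any given exponent.

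**Lemma 2.1** (cf. [AI]). *If $cx^v$ is the $\lambda_0$-leading term of $g\ne0$, then $cT^{\lambda(v)}$ is the leading term of $g(\lambda)$ for all $\lambda$ near $\lambda_0$. The ring $\mathbb K(\lambda_0)$ is an algebraically closed field.*

*Proof.* Choose a simplex around $\lambda_0$ on which $g$ converges. All but finitely many other exponents $v'$ satisfy $\lambda(v')>\lambda(v)$ at its vertices, hence throughout it. The remaining ones satisfy this near $\lambda_0$. This proves the first claim.

Thus $g=cx^v(1+u)$, where the exponents of $u$ are positive on a rational simplicial cone around $\lambda_0$. So $u$ is a power series without constant term in finitely many independent $\lambda_0$-positive monomials, and $g$ is invertible. The valuation ring is a directed union of such power series rings, hence henselian. The residue field is $\mathbb C$ and the value group is divisible, so the field is algebraically closed. ∎

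**Lemma 2.2.** *In a lattice of signature $(p,q)$, suppose that real vectors $y_1,\dots,y_{p-1},w$ span a positive definite $p$-plane, and that $w_n\to w$. Fix $b>0$. For large $n$, the lattice vectors $x\perp w_n$ with $|x^2|\le b$ and all $|x\cdot y_i|\le b$ lie in a fixed finite set and are orthogonal to $w$.*

*Proof.* Reverse the sign of the form on $\langle y_1,\dots,y_{p-1},w_n\rangle^\perp$. The resulting Euclidean norms converge, and the vectors $x$ have bounded norm. So they lie in a finite set. A fixed $x$ with $x\cdot w\ne0$ has $x\cdot w_n\ne0$ for large $n$. ∎

A *root* is a class of square $-2$.

**Lemma 2.3.** *Let $D$ lie in the positive cone of a projective K3 surface. If $\Delta$ is an effective root with $D\cdot\Delta=-k<0$, then $h^0(D)\ge\chi(D)+k-1$.*

*Proof.* The reflection $D-k\Delta$ lies in the positive cone, so $D-\Delta$ does too. Hence $h^2(D-\Delta)=0$, and
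$$h^0(D)\ge h^0(D-\Delta)\ge\chi(D-\Delta)=\chi(D)+k-1.\qquad∎$$

## 3. Fibrations and the Hacking–Keating theorem

A *fibration* means an almost toric fibration $\pi:X\to B=S^2$ with 24 singular fibres, each containing one focus-focus point.

**Lemma 3.1.** *Let $\omega$ be Kähler and let $v\in N$ be primitive. If $v^2>0$, then $v$ is the class of a brane. If $v^2=0$, then $v$ is the fibre class of a fibration.*

*Proof.* Let $u\in H_{\mathbb R}$ satisfy $u\perp\omega$ and $u^2=\omega^2$. There is a K3 complex structure $X_u$ on $X$ with holomorphic form $\omega+i\omega'$, where $[\omega']=u$. This is standard hyperkähler rotation, combined with surjectivity of the period map and Moser's theorem on the connected moduli space of marked K3 surfaces with given Kähler class and orientation [SS2, §3.2]. Smooth curves in $X_u$ are special Lagrangian for $\omega$, and therefore gradable.

For very general $u\perp v$ we have $\operatorname{Pic}X_u=\mathbb Zv$. If $v^2>0$, then one of $\pm v$ is represented by a smooth connected curve. Shifting the grading reverses its orientation.

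If $v^2=0$, then $X_u$ has an elliptic fibration with integral fibres of class $\pm v$. In the 19-dimensional deformation space of $(X_u,v)$, the surfaces with a cuspidal fibre form a proper analytic subset (cf. [Mo, Part II]). The periods $[\omega]+iu$ with $u\perp v$ form a totally real submanifold of real dimension 19. So a very general one avoids this subset. There are then 24 nodal fibres, and their nodes are focus-focus points for $\omega$. ∎

**Lemma 3.2.** *Let $\pi$ be a fibration of $(X,\omega)$ with fibre class $f$.*

1. *Each $c\in f^\perp\otimes\mathbb R$ near $[\omega]$ is the class of a symplectic form $\omega^c$ for which $\pi$ is a fibration, and $\omega^c\to\omega$ as $c\to[\omega]$.*
2. *If some $s\in N$ has $s\cdot f=1$, then $\pi$ has a Lagrangian section.*
3. *For $D\in\bar\omega^\perp$ there is a symplectomorphism $\sigma_D$ that preserves each fibre and adds $D$, modulo $f$, to the class of every section. For $c\perp D$, the corresponding maps for $\omega^c$ can be chosen to converge to $\sigma_D$ as $c\to[\omega]$.*

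We grade $\sigma_D$ so that it preserves the gradings of the fibres.

*Proof.* Take a good cover $\{B_i\}$ of $B$, with each singular value in the closure of only one $B_i$. Let $\{\chi_i\}$ be a subordinate partition of unity.

(1) A closed form $\eta$ with $[\eta]\cdot f=0$ is exact over each $B_i$, say $\eta=d\beta_i$. Then
$$\eta-d\sum\pi^*\chi_i\,\beta_i=-\sum\pi^*d\chi_i\wedge\beta_i$$
vanishes on the fibres and near the singular fibres. Choose such representatives linearly in the class, and add to $\omega$ the representative of $c-[\omega]$.

(3) For a local 1-form $\xi$ on $B$, let $\tau_\xi$ be the time-one flow of the vector field $\omega$-dual to $\pi^*\xi$. It preserves the fibres and satisfies $\tau_\xi^*\omega=\omega+\pi^*d\xi$.

The sheaf $R^1\pi_*\mathbb Z$ is identified with the sheaf of differentials of action coordinates, and $H^1(B,R^1\pi_*\mathbb Z)=\Gamma$. Represent any $D\in\Gamma$ by a cocycle $dI_{ij}$, and put $\xi_i=\sum_j\chi_j\,dI_{ij}$. The maps $\tau_{\xi_i}$ glue to a diffeomorphism that adds $D$ to the classes of sections.

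The forms $d\xi_i$ glue to a 2-form on $B$. Integrating over a section shows that its integral is $\bar\omega\cdot D$. If this vanishes, subtract a global primitive from each $\xi_i$. The resulting map is $\sigma_D$. Every step depends continuously on the symplectic form.

(2) A smooth section exists by Moishezon's classification of genus-one Lefschetz fibrations [Mo]. Translating it as above gives a section $S$ of class $s$ modulo $f$. Then $\omega|_S=d\zeta$ for a 1-form $\zeta$ on $B$, and $\tau_{-\zeta}S$ is Lagrangian. ∎

### The input from [HK]

To a type III K3 surface with split mixed Hodge structure, Hacking and Keating attach a fibration with a Lagrangian section $S_0$. Its base is the dual complex, with the affine singularities split into nodes [HK, §3.2.1]. They prove the following.

- The total space is Kähler, and its Fukaya category is $\psi^*D^b(\mathcal Y_\eta)$ [HK, §3.3 and Theorem 4.2].
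- The equivalence identifies the group of Lagrangian sections with the Picard group. The former is $\bar\omega^\perp$, through $S\mapsto[S]-[S_0]$ [HK, Proposition 4.23].
- If $[\omega]=kh$ with $h$ primitive, then $\mathcal Y_\eta$ is the family of $\bar\omega^\perp$-polarised K3 surfaces at a standard cusp, after a base change of degree $k$ [HK, §1.3].

We need these results in the following form.

**Proposition 3.3.** *Let $\pi$ be a fibration of $(X,\omega)$ with a Lagrangian section $S_0$. Suppose $[\omega]=th$, where $t>0$ and $h$ is primitive integral with $h^2=2d$. Then there are a K3 surface $Y$ over $\Lambda$, an isometry $\bar\omega^\perp\cong\operatorname{Pic}Y$, and an equivalence $\Phi:\mathcal F(X,\omega)\to D^b(Y)$ with these properties.*

(a) *A smooth fibre $\mathbf F$, suitably graded, maps to a skyscraper sheaf. A Lagrangian section of class $S_0+D$ modulo $f$, graded so that its morphisms to $\mathbf F$ have degree 0, maps to $\mathcal O(D)$.*

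(b) *Taking homology classes of branes induces an isometry $K_{\rm num}(Y)\cong N$. The rank of $\Phi\mathbf L$ is $\pm[L]\cdot f$.*

(c) *If $d\ge2$, then $\Phi(\sigma_D\mathbf L)\cong\Phi(\mathbf L)\otimes\mathcal O(D)$ for every brane $\mathbf L$.*

(d) *For any isometry $\bar\omega^\perp\cong\operatorname{Pic}Y$, the moduli point of $Y$ is given by a value, of valuation $t$, of the local parameter at a standard cusp.*

*Proof.* **Reduction to the fibrations of [HK].** We first check that nodal slides preserve the set of objects represented by sections. Over a disc containing one node, let $\vartheta$ be a closed 1-form generating $H^1$ of the preimage. Let $\chi$ be a cutoff function equal to 1 near the node. Adding $\epsilon\,d(\pi^*\chi\,\vartheta)$ to $\omega$ slides the node by $\pm\epsilon$ along its invariant line. Thus slides are realised by paths of cohomologous forms on a fixed smooth fibration.

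The correction in Lemma 3.2(2), applied with parameters, carries every Lagrangian section along such a path. Moser's theorem and (F2) give the claim. This also covers the elementary modifications used in [HK, §4.3], which act by nodal slides [HK, Proposition 3.25].

Now rescale so that $[\omega]$ is integral. Areas of chains bounding loops in the fibres give action coordinates that are well defined modulo $\mathbb Z$. So the transition maps of $B$ lie in $SL_2(\mathbb Z)\ltimes\mathbb Z^2$, and the invariant lines of the nodes are integral. Slide the nodes to rational points. Triangulate $B$ with straight edges and rational vertices, including the nodes. After another rescaling, subdivide into unimodular triangles.

Every such triangulated affine sphere is the dual complex of a type III surface [ABE, Theorem 5.16]. Choose the member of its deformation class with split mixed Hodge structure. By [HK, Lemma 3.18], our fibration agrees with the associated one up to slides. The identification matches the reference sections and is fibred away from the singular fibres. Any Lagrangian section can be isotoped to agree with $S_0$ near those fibres, so it matches all sections up to isotopy.

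**Classes of sections.** Identify $\Gamma$ with $\langle f,S_0\rangle^\perp$. Lagrangian spheres have square $-2$, so the sections have classes
$$S_D=S_0+D-\tfrac12D^2f .$$
These generate $N$, because $\bar\omega^\perp$ contains $U$. The identity $-S_0\cdot S_D=2+D^2/2$ shows that $\bar\omega^\perp\to\operatorname{Pic}Y$ is an isometry. Line bundles likewise generate $K_{\rm num}(Y)$.

**Coefficients and branes.** Extending scalars to $\Lambda$ gives a fully faithful functor $D^b(Y)\to\mathcal F(X,\omega)$. It is an equivalence for our class of branes too (cf. [HK, Remark 4.1]). Indeed, its image is admissible because $D^b(Y)$ is saturated [BV]. By (F3) the image is an orthogonal summand, and each brane lies in it or is orthogonal to it.

An orthogonal brane would pair trivially with every $S_D$. It would therefore be a nullhomologous Maslov-zero torus. No such torus exists in a Kähler K3 surface [EV].

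**Properties (a), (b) and (d).** For every line bundle $\mathcal L$, the space $\operatorname{Ext}^*(\mathcal L,\Phi\mathbf F)$ is one-dimensional. By Serre vanishing, the Hilbert polynomials of the cohomology sheaves of $\Phi\mathbf F$ sum to 1. So $\Phi\mathbf F$ is a shifted skyscraper sheaf, which gives (a).

Part (b) follows from (F3), since sections and line bundles generate the two nondegenerate lattices. Part (d) holds because $\psi$ preserves the valuation.

**Property (c).** By (a), the autoequivalence $\mathcal O(-D)\otimes\Phi\sigma_D\Phi^{-1}$ fixes every line bundle. By the Hilbert polynomial argument, it sends skyscraper sheaves to skyscraper sheaves. Hence it is induced by an automorphism $g$ of $Y$ [H1, Corollary 5.23].

This automorphism acts trivially on $\operatorname{Pic}Y$, and hence on the discriminant group $\mathbb Z/2d$. It acts by $\pm1$ on the transcendental lattice, which has odd rank. For $d\ge2$ the sign must be $+1$, so $g$ is the identity by the Torelli theorem. ∎

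## 4. Fukaya's trick

Let $\mathbf L_1,\dots,\mathbf L_s$ be branes in $(X,\omega)$ that meet transversely and have no triple points. Let $\Pi=H_2(X,\bigsqcup L_i)$ be the second homology of the mapping cone of $\bigsqcup L_i\to X$. Symplectic area defines a homomorphism $a_0:\Pi\to\mathbb R$.

**Proposition 4.1.** *For every $a\in\operatorname{Hom}(\Pi,\mathbb R)$ near $a_0$, there is a symplectic form $\omega_a$ that equals $\omega$ near the $L_i$ and has area homomorphism $a$. These forms tend to $\omega$ as $a\to a_0$, and the $\mathbf L_i$ are branes for each of them.*

*In suitable finite bases, each $A_\infty$ structure constant of the subcategory they span in $\mathcal F(X,\omega_a)$ is a convergent series*
$$\sum_{\beta\in\Pi}n_\beta T^{a(\beta)},$$
*where the integers $n_\beta$ do not depend on $a$.*

*Proof.* Let $W$ be a regular neighbourhood of $\bigcup L_i$. The map $\bigsqcup L_i\to W$ is bijective on $H_2$ and injective on $H_1$. Hence $\Pi$ injects into $H_2(X,W)$. We can therefore represent $a-a_0$ by a closed form that vanishes on $W$ and depends linearly on $a-a_0$. Add this form to $\omega$.

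Choose regular Floer and perturbation data for $\omega$ subject to two restrictions.

- All Hamiltonian terms are supported in $W$. This suffices for transversality, because each solution maps a neighbourhood of its boundary into $W$.
- All almost complex structures take values in one relatively compact open subbundle of the bundle of tame structures. We choose it fibrewise contractible and containing the $J_{L_i}$. A ball of radius less than 1 in Cayley coordinates will do.

For $a$ in a fixed neighbourhood of $a_0$, the form $\omega_a$ tames all these structures and gives the same Hamiltonian vector fields. The moduli spaces and their orientations are therefore independent of $a$.

Choose a base point on each $L_i$ and a path from it to a base point of $X$. Use paths in the Lagrangians to close each Hamiltonian chord $y$ to a loop, and choose a 2-chain bounding that loop. A polygon $u$ with output $y_0$ and inputs $y_j$ then defines a class $[u]\in\Pi$. Its topological energy has the form
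$$a([u])+\epsilon_a(y_0)-\sum_j\epsilon_a(y_j).$$
Rescaling the generators removes the terms $\epsilon_a$. Let $n_\beta$ be the signed count of rigid polygons of class $\beta$. Convergence is Gromov compactness for $\omega_a$. ∎

## 5. Rational classes: the mirror map

**Theorem 5.1.** *The marked surface $Y$ of Proposition 3.3 is the point $p_{\bar\omega^\perp}(\bar\omega)$.*

Together with Lemmas 3.1 and 3.2, this proves Theorem A for $\rho=19$. The idea is to vary $[\omega]$ in a plane. The two-variable mirror map preserves every nearby rational direction, and this forces it to be the identity.

*Proof.* **Step 1: a plane of classes.** Rescale so that $[\omega]=h$, and regard $h$ as an element of $\Gamma=\langle f,S_0\rangle^\perp$. Primitive vectors of given square in $\Gamma$ form one orbit under isometries. So $h=e_1+de_2$ in some hyperbolic plane $P=\langle e_1,e_2\rangle\subset\Gamma$. Put $M_0=P^\perp$. Then
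$$h^\perp=M_0\oplus\mathbb Z(e_1-de_2).$$

By proper discontinuity, there is a primitive $A_0\in M_0$ of positive square whose stabiliser in $O(h^\perp)$ fixes $M_0$ pointwise. Apply a product of reflections in roots of $h^\perp$ to all these choices, and change the sign of $A_0$ if necessary. We may then assume that $A_0$ is nef on $Y$. Put $A=4A_0$.

We use Saint-Donat's theorems [SD] in the following form. Four times a nef and big class embeds the ADE model of a K3 surface as a projectively normal surface whose ideal is generated by quadrics.

The space $\mathcal M_{M_0}$ is the symmetric square of the $j$-line, through $\tau_1e_1+\tau_2e_2\mapsto\{j(\tau_1),j(\tau_2)\}$ [CD]. Let $\nu:\mathbb A^2\to\mathcal M_{M_0}\to\mathcal M_A$ be the resulting finite morphism. From now on, $j(q)=q^{-1}+744+\cdots$ denotes the $q$-expansion.

**Step 2: a family of mirrors.** For $i=0,1,2$, choose Lagrangian sections $\mathbf S_i$ of class $S_{iA}$, in general position and graded as in Proposition 3.3(a). Their classes are orthogonal to $P$, and $\Pi=H/\langle S_0,S_A,S_{2A}\rangle$.

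Apply Proposition 4.1 and rescaling. We obtain forms $\omega_c$ for all $c=ae_1+be_2$ in an open cone $\Sigma$ around $h$, inside the positive quadrant. The structure constants are fixed series in two variables $x_1,x_2$, evaluated at $(T^a,T^b)$.

For $c$ near $h$, Moser's theorem identifies $\omega_c$ with the form $\omega^c$ of Lemma 3.2, by a diffeomorphism close to the identity. Being a section is a $C^1$-open condition. So, after shrinking $\Sigma$, the $\mathbf S_i$ are Lagrangian sections of a fibration for each $\omega_c$. For rational $c$, Proposition 3.3 identifies them with the line bundles $\mathcal O(iA)$ on a K3 surface $Y_c$. We take $Y_h=Y$.

Fix $c_\infty\in\Sigma$ of irrational slope, and let $\mathbb K=\mathbb K(c_\infty)$ be the field of Lemma 2.1. Let $R\subset\mathbb K$ be the $\mathbb C$-algebra generated by $j(x_1)$, $j(x_2)$ and the finitely many coefficients of $\mu^1$ and $\mu^2$. Evaluation at any $c\in\Sigma$ is a $\Lambda$-point of $\operatorname{Spec}R$.

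We will invert finitely many elements of $R$ that do not vanish at $h$. Call $c=(a,b)$ *good* if $a,b$ are coprime integers and its slope is sufficiently close to that of $c_\infty$. By Lemma 2.1, the good points survive these localisations and are Zariski dense.

For $i<k$, the group $HF^*(\mathbf S_i,\mathbf S_k)$ at $h$ is concentrated in degree 0. After localising, the Floer complex over $R$ is therefore homotopy equivalent to a free module $V_{ik}$ in degree 0. We may also assume that the product $V_{12}\otimes V_{01}\to V_{02}$ is surjective. Its kernel cuts out a closed subscheme
$$\mathcal Z\subset\mathbb P(V_{12})\times_R\mathbb P(V_{01}).$$

At a good $c$, the class $A$ has no higher cohomology on $Y_c$. Since $A$ is divisible by 4, Lemma 2.3 shows that it is nef. By Saint-Donat's theorems, the fibre of $\mathcal Z$ at $h$, or at a good $c$, is the diagonally embedded ADE model of $(Y_c,A)$.

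By density of the good points, the generic fibre has the same Hilbert polynomial as the fibre at $h$. Since $R$ is a domain, $\mathcal Z$ is flat there. After a further localisation it is a family of polarised ADE K3 surfaces. It defines a morphism
$$\mu:\operatorname{Spec}R\to\mathcal M_A .$$

**Step 3: rigidity.** At good points, $\mu$ lands in the closed image of $\nu$. So the generic point lifts to some $(J_1,J_2)\in\mathbb K^2$. For good $c$, the pair $\{J_1(c),J_2(c)\}$ is then the moduli point of an $M_0$-polarisation of $Y_c$. Since $M_0$ is unimodular, this polarisation extends to an isometry $c^\perp\cong\operatorname{Pic}Y_c$.

Consider a standard cusp $U\oplus\mathbb Zc=U'\oplus\mathbb Zc'$. The complement of $U'$ in $U\oplus P$ is a hyperbolic plane. In a suitable basis of it, $c'=(a',b')$ with positive integers satisfying $a'b'=ab$. Proposition 3.3(d) therefore gives
$$\{J_1(c),J_2(c)\}=\{j(q_c^{a'}),\,j(q_c^{b'})\},\qquad \operatorname{val}q_c=1,$$
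where $a'$, $b'$ and $q_c\in\Lambda$ depend on $c$.

Each $J_i$ thus has negative valuation. Inverting the power series $1/j$, write $J_i=j(q_i)$ with
$$q_i=\gamma_i\,x^{\beta_i}\exp(u_i)\in\mathbb K .$$
Here $\gamma_i\in\mathbb C^\times$, the exponent $\beta_i$ is a rational linear form in $(a,b)$, and $u_i$ is zero or has positive valuation.

For good $c$ we have $q_i(c)=q_c^{\beta_i(c)}$, and the numbers $\beta_i(c)$ are positive integers with product $ab$. Hence $\beta_1\beta_2=ab$ as quadratic forms. After swapping indices, $\beta_1=ra$ and $\beta_2=b/r$ with $r>0$. The good vectors generate $\mathbb Z^2$, so integrality forces $r=1$.

It follows that $q_1(c)^b=q_2(c)^a$ for every good $c$. That is,
$$\gamma_1^b=\gamma_2^a,\qquad b\,u_1(c)=a\,u_2(c).$$
The first equation gives $\gamma_1=\gamma_2=1$, again because the good vectors generate $\mathbb Z^2$. If either $u_i$ were nonzero, both would be. By Lemma 2.1, the ratio of their leading coefficients would then equal $a/b$ for every good $c$, which is impossible. So $q_i=x_i$.

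The morphisms $\mu$ and $\nu(j(x_1),j(x_2))$ now agree at the generic point, hence on all of $\operatorname{Spec}R$. Evaluating at $h$ gives
$$[Y,A]=\nu\big(j(T),j(T^d)\big)=p_A(h).$$

**Step 4: the marking.** Both $[Y]$ and $p_{h^\perp}(h)$ are generic points of $\mathcal M_{h^\perp}$. It remains to show that $\mathcal M_{h^\perp}\to\mathcal M_A$ is generically injective.

Suppose two periods with Picard lattice $h^\perp$ are related by an isometry of $U\oplus\Gamma$ fixing $A$. This isometry preserves $h^\perp$. So it fixes $M_0$ and acts by a sign on $e_1-de_2$. If the sign is negative, compose with $-1$ on $U\oplus P$, which does not move the periods. The result fixes $h^\perp$ pointwise. Hence the two periods give the same point of $\mathcal M_{h^\perp}$. ∎

## 6. Passing to the limit

Let $\omega$ be of projective type. Let $\omega_n\to\omega$ in $C^\infty$ be symplectic forms whose classes $w_n$ are rational and orthogonal to $N$.

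Fix a nonprincipal ultrafilter $\mathcal U$ on the indices. "Almost all $n$" means all $n$ in some set belonging to $\mathcal U$. Let $\Lambda^*=\prod_{\mathcal U}\Lambda$. Both $\Lambda$ and $\Lambda^*$ are algebraically closed fields of cardinality $2^{\aleph_0}$.

**Proposition 6.1.** *Let $\mathcal A\subset\mathcal F(X,\omega)$ be the full subcategory on finitely many branes $\mathbf L_i$. For large $n$ there are branes $\mathbf L_{i,n}$ in $(X,\omega_n)$, in the same homology classes and spanning subcategories $\mathcal A_n$, with these properties.*

1. *The Floer complexes of $\mathcal A_n$ have graded dimensions independent of $n$. There is a field isomorphism $\kappa:\Lambda\to\Lambda^*$ with $\kappa_*\mathcal A\simeq\prod_{\mathcal U}\mathcal A_n$.*
2. *Suppose we are given $f$, a class $A\in\bar\omega^\perp$ of positive square, finitely many modular forms $\varphi$ for $\mathcal M_A$, and a countable subfield $k_0\subset\mathbb C$. Then $\kappa$ can be chosen $k_0$-linear and such that $\kappa(\varphi(T^{\bar\omega}))=(\varphi(T^{\bar w_n}))_n$.*
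3. *Suppose $\mathbf L_j=\sigma\mathbf L_i$, where $\sigma$ is a graded symplectomorphism that is a limit of graded $\omega_n$-symplectomorphisms $\sigma_n$. Then $\mathbf L_{j,n}\cong\sigma_n\mathbf L_{i,n}$ for large $n$.*

*Proof.* Move the branes into general position by Hamiltonian diffeomorphisms. This does not affect (3), because the flows of the same Hamiltonians for $\omega_n$ converge to these diffeomorphisms.

Let $V\subset\mathbb R$ be the $\mathbb Q$-span of $a_0(\Pi)$, and let $\lambda_0:V\to\mathbb R$ be the inclusion. The class $w_n$ vanishes on $N$, which is the kernel of $[\omega]:H\to\mathbb R$. So there are linear maps $\lambda_n:V\to\mathbb Q$ with $\lambda_n\to\lambda_0$ and $w_n=\lambda_n\circ[\omega]$. Put $a_n=\lambda_n\circ a_0$.

By Moser's theorem, diffeomorphisms tending to the identity identify $\omega_n$ with the form $\omega_{a_n}$ of Proposition 4.1. We make this identification and take $\mathbf L_{i,n}=\mathbf L_i$.

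**Parts (1) and (2).** The structure constants are elements $g\in\mathbb K(\lambda_0)$. The values $g(\lambda_0)$ give $\mathcal A$, and the values $g(\lambda_n)$ give $\mathcal A_n$. The series $\varphi(T^{\bar\omega})$ also come from $\mathbb K(\lambda_0)$, because $\lambda\circ\bar\omega$ stays in the positive cone of $A^\perp$ for $\lambda$ near $\lambda_0$.

These elements and $k_0$ generate a countable field. It embeds in $\Lambda$ by $g\mapsto g(\lambda_0)$. By Lemma 2.1 it also embeds in $\Lambda^*$, by $g\mapsto(g(\lambda_n))_n$. Both targets are algebraically closed of transcendence degree $2^{\aleph_0}$ over it. Take $\kappa$ to be an isomorphism over this field.

**Part (3).** The diffeomorphisms $g_n=\sigma_n\sigma^{-1}$ tend to the identity, and $g_n\mathbf L_j=\sigma_n\mathbf L_i$. Thus $g_nL_j$ is the graph of a small closed 1-form on $L_j$. For $\beta\in H_2(X,L_j)$, the $\omega_n$-area of $g_{n*}\beta$ is
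$$a_n(\sigma_*^{-1}\beta)=\lambda_na_0(\sigma_*^{-1}\beta)=\lambda_na_0(\beta)=a_n(\beta).$$
The map $H_2(X,L_j)\to H_1(L_j)$ is onto, so the 1-form is exact. After composing with small Hamiltonian diffeomorphisms, we may assume $g_nL_j=L_j$.

Use the exponential map of a metric for which $L_j$ is totally geodesic to join $g_n$ to the identity. This gives small diffeomorphisms $g_n^t$ preserving $L_j$. Each $(g_n^t)_*J_{L_j}$ is tame. It has no discs on $L_j$ and no spheres, since $J_{L_j}$ has none. Now apply (F1). ∎

Let $\mathcal D=\prod_{\mathcal U}\mathcal F(X,\omega_n)$. This is the colimit, over $I\in\mathcal U$, of the products over $n\in I$. It is $\Lambda^*$-linear, pretriangulated and split-closed. Proposition 6.1 gives a fully faithful $\kappa$-semilinear functor $K\mapsto(K_n)$ from the subcategory split-generated by $\mathcal A$ into $\mathcal D$.

**Proposition 6.2.** *Homology classes of branes induce an isometry $v:K_{\rm num}(\mathcal F(X,\omega))\to N$.*

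*Suppose further that Proposition 3.3 applies to each $\omega_n$, and that the classes of the $\mathbf L_i$ generate $N$. Then for $K$ split-generated by $\mathcal A$, the object $K_n$ has class $v(K)\in H\cap w_n^\perp$ for almost all $n$.*

*Proof.* A suitable sequence $\omega_n$ always exists. Write $\omega$ as the real part of a holomorphic 2-form. By local Torelli, nearby classes are represented by real parts of nearby holomorphic 2-forms, and these are Kähler after hyperkähler rotation. Take rational classes in $N^\perp\otimes\mathbb Q$ tending to $[\omega]$. Their orthogonal complements contain $U$, so Lemmas 3.1 and 3.2 provide fibrations with Lagrangian sections.

Primitive vectors of positive square generate $N$. By Lemma 3.1 we can therefore enlarge any finite set of branes so that its classes generate $N$.

Let $K,K'$ be split-generated by $\mathcal A$. For almost all $n$, the groups $\operatorname{Ext}^*(K_n,K'_n)$ lie in a fixed range of degrees. This holds for the branes and passes to cones and summands. Hence $\chi(K_n,K_n')=\chi(K,K')$ for almost all $n$.

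Let $v_n\in H\cap w_n^\perp$ be the class of $K_n$ given by Proposition 3.3(b). For almost all $n$,
$$v_n^2=-\chi(K,K),\qquad v_n\cdot[L_i]=-\chi(K,\mathbf L_i).$$
Since $N_{\mathbb R}$ contains a positive definite plane, Lemma 2.2 applies. It shows that $v_n$ equals a fixed vector $v(K)\in N$ for almost all $n$.

This vector is determined by the numbers $\chi(K,\mathbf L_i)$, so it is independent of all choices. We have $v(K)\cdot v(K')=-\chi(K,K')$, and $v$ is onto. As $N$ is nondegenerate, the result follows. ∎

## 7. Proof of Theorem A for $\rho\le18$

By Lemma 3.1, choose a fibration $\pi$ with fibre class $f$ and a brane $\mathbf C$ with $r=[C]\cdot f\ne0$.

### Step 1: approximation by fibrations with sections

The subgroup $[\omega]\cdot(H\cap f^\perp)\subset\mathbb R$ has rank $21-(\rho+1)\ge2$, so it is dense. Hence there are $s_n\in H$ with $s_n\cdot f=1$ and $s_n\cdot[\omega]\to0$.

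On the lattice $N^\perp$, each $s_n$ is an integral functional. It is therefore either zero or of norm bounded below. So the distance from $[\omega]$ to the rational subspace $(N^\perp\cap s_n^\perp)\otimes\mathbb R$ tends to zero. Choose rational classes $w_n$ in these subspaces with $w_n\to[\omega]$.

Put $\omega_n=\omega^{w_n}$, as in Lemma 3.2(1). By Lemma 3.2(2), $\pi$ has an $\omega_n$-Lagrangian section. Proposition 3.3 gives equivalences
$$\Phi_n:\mathcal F(X,\omega_n)\to D^b(Y_n),\qquad \bar\omega^\perp\subset\bar w_n^\perp=\operatorname{Pic}Y_n .$$
The primitive vectors on the rays of the $w_n$ have squares tending to infinity, because the limiting ray is irrational and has positive square. So Proposition 3.3(c) applies for large $n$.

Whenever we apply Proposition 6.1 to a set of branes containing $\mathbf C$, write $E_n=\Phi_n\mathbf C_n$. This complex has rank $\pm r\neq0$. Since the characteristic is zero, the trace makes $\mathcal O$ a direct summand of $E_n^\vee\otimes E_n$.

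Let $D\in\bar\omega^\perp$, and suppose the set also contains $\sigma_D\mathbf C$. By Lemma 3.2(3), Proposition 6.1(3) and Proposition 3.3(c), that brane is transferred to $E_n(D)$.

### Step 2: a common polarisation

Choose $D\in\bar\omega^\perp$ of positive square and orthogonal to no root of $\bar\omega^\perp$. By Lemma 2.2, for large $n$ it is orthogonal to no root of $\operatorname{Pic}Y_n$. Pass to a subsequence, and change the sign of $D$ if necessary, so that $D$ lies in the positive cone of every $Y_n$.

Apply Proposition 6.1 to $\mathbf C$ and $\sigma_D\mathbf C$. It shows that
$$h^0(Y_n,D)\le\dim\operatorname{Hom}(E_n,E_n(D))$$
is bounded. By Lemma 2.3, $|D\cdot\Delta|$ is then bounded over all effective roots $\Delta$ with $D\cdot\Delta<0$. By Lemma 2.2, for large $n$ these roots lie in a fixed finite subset of $\bar\omega^\perp$.

A generic segment from the ample cone to $D$ crosses exactly the walls of these roots, once each. So the ample class in the Weyl orbit of $D$ is obtained by applying each of the corresponding reflections once, in some order. It therefore lies in a fixed finite subset of $\bar\omega^\perp$.

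Pass to a subsequence on which this class is constant, and let $A$ be three times it. Then $A\in\bar\omega^\perp$ is very ample on every $Y_n$. We take the ultrafilter $\mathcal U$ on this subsequence.

### Step 3: the limit surface

The embeddings by $|A|$ make the $Y_n$ points of a Hilbert scheme of smooth K3 surfaces, which has finite type. Choose a countable field $k_0\subset\mathbb C$ over which this scheme, its morphism to $\mathcal M_A$, and the Baily–Borel embedding of $\mathcal M_A$ are defined.

There is $I\in\mathcal U$ such that all the points with $n\in I$ lie in one affine chart. They define a smooth projective family $\mathcal Y_I$ over the product ring $\Lambda^I$. Let $Y^*$ be its base change to $\Lambda^*$.

By Theorem 5.1, $(Y_n,A)$ has moduli point $p_A(\bar w_n)$. Choose $\kappa$ as in Proposition 6.1(2). Then $(Y^*,A)$ has moduli point $\kappa(p_A(\bar\omega))$, so
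$$Y^*\cong\kappa_*Y_{\omega,f}.\tag{7.1}$$

Use the $\Phi_n$ to identify $\mathcal D$ with $\prod_{\mathcal U}\operatorname{Perf}Y_n$, regarded as a symmetric monoidal stable $\infty$-category. Restriction to the fibres gives a monoidal functor
$$\operatorname{Perf}Y^*=\operatorname*{colim}_{I\in\mathcal U}\operatorname{Perf}\mathcal Y_I\longrightarrow\mathcal D .$$
This functor is fully faithful. Indeed, $\operatorname{RHom}$ between perfect complexes on $\mathcal Y_I$ is a perfect $\Lambda^I$-complex and commutes with base change. Any perfect $\Lambda^I$-complex is the product of its fibres at $n\in I$. We regard $\operatorname{Perf}Y^*$ as a full subcategory of $\mathcal D$.

Put $\mathcal G=\mathcal O\oplus\mathcal O(A)\oplus\mathcal O(2A)$. By [Or, Theorem 4], it split-generates the derived categories of $Y_n$ and of $Y^*$.

**Lemma 7.1.** *Let $K=(K_n)\in\mathcal D$. Suppose that $\operatorname{Ext}^*(\mathcal G,K_n)$ has bounded total dimension and lies in a fixed range of degrees. Then $K\in\operatorname{Perf}Y^*$.*

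*Proof.* The functor $\operatorname{Hom}_{\mathcal D}(-,K)$ on $D^b(Y^*)$ is cohomological and of finite type. On a smooth projective variety every such functor is representable [BV, Theorem 1.1]. We obtain $K'\in\operatorname{Perf}Y^*$ and a morphism $K'\to K$ that induces isomorphisms on all $\operatorname{Ext}^j(\mathcal G,-)$.

For each $j$, the morphism $K'_n\to K_n$ has the same property for almost all $n$. Both sides vanish outside a fixed range of degrees, so only finitely many $j$ matter. Since $\mathcal G$ generates, $K_n'\to K_n$ is an isomorphism for almost all $n$. ∎

### Step 4: generation

Apply Proposition 6.1 to any finite set of branes that contains $\mathbf C,\sigma_A\mathbf C,\sigma_A^2\mathbf C$ and whose classes generate $N$. Put $E=(E_n)\in\mathcal D$. These three branes map to $E$, $E(A)$ and $E(2A)$.

Let $\mathcal T\subset\mathcal D$ be the subcategory that these three objects split-generate. It contains $E\otimes K'$ for every $K'\in\operatorname{Perf}Y^*$.

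Let $K=(K_n)$ be the image of any brane in the set. We have
$$\operatorname{Ext}^*(\mathcal O(iA),E_n^\vee\otimes K_n)=\operatorname{Ext}^*(E_n(iA),K_n).$$
For $i=0,1,2$, the right side is bounded in dimension and degree by Proposition 6.1(1). Lemma 7.1 gives
$$E^\vee\otimes K\in\operatorname{Perf}Y^* .$$
Now $K$ is a summand of $E\otimes(E^\vee\otimes K)$, so $K\in\mathcal T$.

Any brane can be included in the finite set. Therefore $\mathbf C,\sigma_A\mathbf C,\sigma_A^2\mathbf C$ split-generate the whole Fukaya category, and
$$\kappa_*\mathcal F(X,\omega)\simeq\mathcal T.\tag{7.2}$$

### Step 5: the Brauer class

The object $E$ need not lie in $\operatorname{Perf}Y^*$. By Step 4, however, the algebra $\mathcal B=E^\vee\otimes E$ does. Its rank is $r^2\ne0$, so it has full support. The map
$$\mathcal B\otimes\mathcal B^{\rm op}\to\mathcal End(\mathcal B)$$
is an equivalence, because it is one on every $Y_n$. Thus $\mathcal B$ is a derived Azumaya algebra on $Y^*$.

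We use Toën's classification of such algebras [To]; see also [AG]. On a smooth projective variety, every derived Azumaya algebra has the form $\mathcal End(\mathcal E)$, where $\mathcal E$ is a perfect complex twisted by a Brauer class $\alpha^*$. The functor $\mathcal K\mapsto\mathcal E^\vee\otimes\mathcal K$ identifies $D^b(Y^*,\alpha^*)$ with the compact $\mathcal B$-modules. (The additional invariant in $H^1_{\text{ét}}(Y^*,\mathbb Z)$ vanishes because $Y^*$ is normal.)

The functor $K\mapsto E^\vee\otimes K$ also identifies $\mathcal T$ with the compact $\mathcal B$-modules. It sends the generators $E(iA)$ to the compact generators $\mathcal B(iA)$. It is fully faithful because
$$\operatorname{RHom}_{\mathcal B}(\mathcal B(iA),E^\vee\otimes K)=\operatorname{RHom}(\mathcal O(iA),E^\vee\otimes K)=\operatorname{RHom}_{\mathcal D}(E(iA),K).$$

Hence $\mathcal T\simeq D^b(Y^*,\alpha^*)$. Combine this with (7.1) and (7.2), and apply $\kappa^{-1}$. We obtain a $\Lambda$-linear equivalence
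$$\mathcal F(X,\omega)\simeq D^b(Y_{\omega,f},\alpha).$$

It remains to find the order of $\alpha$. If $K\in\mathcal T$ corresponds to $\mathcal K$, then $E^\vee\otimes K\cong\mathcal E^\vee\otimes\mathcal K$. Taking $K=E$ gives $\operatorname{rk}\mathcal E=\pm r$. By Propositions 3.3(b) and 6.2, for almost all $n$,
$$\operatorname{rk}\mathcal K=\pm\operatorname{rk}K_n=\pm\,v(K)\cdot f .$$
So the ranks of $\alpha$-twisted complexes form the group $f\cdot N=m\mathbb Z$. This says that $\alpha$ has index $m$ over the function field.

For a surface over an algebraically closed field of characteristic zero, index equals order [dJ]. The Brauer group of a smooth surface injects into that of its function field. Therefore $\alpha$ has order $m$. This proves Theorem A. ∎

### Proof of Theorem B

The isometry is Proposition 6.2. On a twisted projective K3 surface, a skyscraper sheaf has a nonzero isotropic numerical class. On an untwisted one, this class and that of $\mathcal O$ span a copy of $U$. This proves necessity in (1) and (2).

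Sufficiency follows from Theorem A, since an isotropic basis vector of a sublattice $U\subset N$ has $m=1$. ∎
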